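\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\bo}{\partial M}
\newcommand{\ti}{\tilde}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title[Lens rigidity, analytic and smooth]{The lens rigidity conjecture is true for analytic metrics and false for smooth ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The lens data of a compact Riemannian manifold with boundary record where, in which direction, and after what length each entering geodesic leaves. The lens rigidity conjecture asserts that these data determine a non-trapping manifold up to isometry. We prove it for analytic manifolds, with no condition on conjugate points or on the shape of the boundary. It is enough that one geodesic tangent to the boundary escapes, and if all of them do, the lengths are not needed. For smooth metrics we show that the conjecture is false: an explicit non-trapping analytic disc with concave boundary has nontrivial smooth deformations that preserve its lens data.
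\end{abstract}

\maketitle

\section{An introduction, with the theorems to be proved}

Let $(M,g)$ be a compact, connected Riemannian manifold of dimension $n\geq2$ with nonempty boundary $\bo$, and let $SM$ be its bundle of unit vectors. For $v\in SM$, let $\ell(v)\in[0,\infty]$ be the supremum of the times $T$ for which the geodesic $\gamma_v$ is defined in $M$ on $[0,T]$. Thus a geodesic which only grazes the boundary is allowed to go on. The manifold is non-trapping if $\ell$ is everywhere finite. For $v\in\p SM$ with $\ell(v)<\infty$, we put
\[\Sigma(v)=\dot\gamma_v(\ell(v))\in\p SM.\]
This is the scattering map, and the pair $(\Sigma,\ell|_{\p SM})$ is the lens data.

To compare two manifolds $(M_i,g_i)$, $i=1,2$, with a common boundary $\bo$, one uses the map $\Lambda:\p SM_1\to\p SM_2$ which preserves the base point, the inward normal component, and the direction of the tangential component.

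\begin{definition}
Suppose that $\Lambda\circ\Sigma_1=\Sigma_2\circ\Lambda$, the two sides having the same domain. The manifolds have the same lens data if, in addition, $\ell_1=\ell_2\circ\Lambda$. They have the same scattering data if, instead, $g_1$ and $g_2$ induce the same metric on $\bo$.
\end{definition}

The lens rigidity conjecture, in the form given by Vargo \cite{V} (see also \cite{SU}), is the following.

\begin{conjecture}\label{conj}
Two non-trapping manifolds with the same lens data are isometric by a diffeomorphism which is the identity on $\bo$.
\end{conjecture}

For simple manifolds this is Michel's boundary rigidity conjecture \cite{Mi}, settled for surfaces by Pestov and Uhlmann \cite{PU}. Guillarmou, Mazzucchelli and Tzou \cite{GMT} proved lens rigidity for non-trapping surfaces without conjugate points, whatever the shape of the boundary. For $n\geq3$, Stefanov, Uhlmann and Vasy \cite{SUV} proved it in the presence of a strictly convex foliation. Stefanov and Uhlmann \cite{SU} obtained a local result near generic metrics having enough geodesics free of conjugate points. Manifolds that fail to be lens rigid have long been known \cite{CK}, but to our knowledge all of them have trapped geodesics.

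In the analytic category, Vargo \cite{V} proved Conjecture \ref{conj} under an additional hypothesis: each component of $S(\bo)$ must contain a vector whose base point is conjugate to no boundary point of its geodesic. The hypothesis comes from the boundary determination theorem of \cite{SU}. Herreros and Vargo \cite{HV} dispensed with the lengths and allowed a magnetic field, still under a restriction on conjugate points, and the hypothesis reappears in the Lorentzian results of Yi and Zhang \cite{YZ}. Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{BGJ} allowed trapping. They showed that the scattering data suffice among analytic manifolds with strictly convex boundary, no conjugate points, and a hyperbolic trapped set.

Our first theorem asks only about the escape of the geodesics tangent to the boundary.

\begin{theorem}\label{thm analytic}
Let $(M_i,g_i)$, $i=1,2$, be compact, connected, analytic Riemannian manifolds with a common analytic boundary $\bo$. Assume one of the following.
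\begin{itemize}
\item[(a)] They have the same lens data, and $\ell_1(v)<\infty$ for at least one unit vector $v$ tangent to $\bo$.
\item[(b)] They have the same scattering data, and $\ell_1(v)<\infty$ for every unit vector $v$ tangent to $\bo$.
\end{itemize}
Then there is an analytic diffeomorphism $\phi:M_1\to M_2$ with $\phi|_{\bo}=id$ and $\phi^*g_2=g_1$.
\end{theorem}

\begin{corollary}
Conjecture \ref{conj} holds for analytic manifolds. Moreover, an analytic manifold which is non-trapping, or whose boundary is strictly convex, is determined among all analytic manifolds by its scattering data.
\end{corollary}

The corollary contains the rigidity theorems of \cite{V} and \cite{BGJ}. The escape conditions in Theorem \ref{thm analytic} are needed. Part (a) can fail when no tangent geodesic escapes (Example \ref{ex band}), and part (b) can fail when a single geodesic is trapped (Example \ref{ex cap}).

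Our second theorem shows that analyticity is needed as well, and for both metrics. Let $g_{\mathrm{rd}}$ be the round metric on the unit sphere $S^2\subset\R^3$.

\begin{theorem}\label{thm smooth}
Let
\[M=\{x\in S^2:x_3\leq\tfrac12\},\qquad g=e^{2\epsilon x_2x_3}g_{\mathrm{rd}},\]
where $\epsilon>0$ is sufficiently small. There is a smooth family of functions $h_s\in C^\infty(M)$, $|s|<s_0$, vanishing on a fixed neighborhood of $\bo$ and with $h_0=0$, such that the metrics $e^{2h_s}g$ are all non-trapping and all have the same lens data, while no two of them are related by an isometry fixing the points of $\bo$. In particular, Conjecture \ref{conj} is false for $C^\infty$ metrics.
\end{theorem}

Thus the absence of conjugate points cannot be dropped from the theorem of \cite{GMT}. Note that the boundary in Theorem \ref{thm smooth} is concave. We do not decide the smooth conjecture for strictly convex boundaries or for $n\geq3$, and Michel's conjecture is not affected.

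The proof of Theorem \ref{thm smooth} is modeled on Guillemin's Nash--Moser construction of Zoll surfaces \cite{Gu}. Related uses of that method appear in \cite{AMN} and, for local return maps, in \cite{E}; spheres of revolution with conjugate geodesic flows are studied in \cite{AM}. Our geodesics do not close up, so the Funk transform no longer inverts the linearized problem. In its place we use the cancellation of singularities at conjugate points, a phenomenon studied by Monard, Stefanov and Uhlmann \cite{MSU}.

Theorem \ref{thm analytic} is proved in Sections 2--4. Theorem \ref{thm smooth} is proved in Sections 5 and 6, which can be read independently.

\section{Recovering the metric on a collar of the boundary}

In this section $M_1$ and $M_2$ are analytic and have either the same lens data or the same scattering data. We identify $\p SM_1$ with $\p SM_2$ by $\Lambda$, and write simply $\p SM$ and $\Sigma$.

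In boundary normal coordinates $(x',x^n)$, each metric reads $(dx^n)^2+g_{\alpha\beta}dx^\alpha dx^\beta$. The coefficients continue analytically to a two-sided collar $|x^n|<\delta_0$. Attaching its outer half to $M_i$, we obtain an open manifold $\ti M_i$, with geodesics $\gamma^i_v$ and geodesic flow $\Phi^i_t$. Let $\phi_0$ be the map between the two collars which is the identity in these coordinates. We call a component of $\bo$ \emph{good} if $\phi_0$ is an isometry on its collar, and \emph{bad} otherwise. By analyticity, it suffices to test this near one point. Over a good component, $\Lambda=d\phi_0$.

Since $M_i$ is compact, $\ell_i$ is upper semicontinuous. The velocity vectors of a geodesic at points of $\bo$ will be called its \emph{contacts}. As $x^n$ is analytic along geodesics, the contacts occur at isolated times, unless the geodesic lies in $\bo$ forever. In the collar, geodesics satisfy
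\begin{equation}\label{normal eq}
\ddot x^n=\tfrac12\,\p_ng_{\alpha\beta}\,\dot x^\alpha\dot x^\beta.
\end{equation}
For $v\in S(\bo)$, let $Q_i(v)$ be the value of the right side for $g_i$. It is negative in convex directions and positive in concave ones.

Let $\cR$ be the set of pairs $(v,w)$ in the domain of $\Sigma$ with $\Sigma(v)=\Sigma(w)$. For such a pair, $\tau_i(v,w)=\ell_i(v)-\ell_i(w)$ is the only time in which $\Phi^i$ carries $v$ to $w$ without leaving $M_i$. Put
\[c(v,w)=\tau_2(v,w)-\tau_1(v,w).\]
In particular $c(v,\Sigma(v))=\ell_2(v)-\ell_1(v)$. The next lemma extends a first variation argument of \cite{Mi} to geodesics with tangencies.

\begin{lemma}\label{lem c}
The function $c$ is locally constant on $\cR$.
\end{lemma}

\begin{proof}
For equal lens data $c=0$, so assume equal scattering data. Then $\Lambda$ is analytic. If $(v_j,w_j)\to(v,w)$ in $\cR$, the numbers $\tau_i(v_j,w_j)$ are bounded, by semicontinuity. Any limit of them is a time in which $\Phi^i$ carries $v$ to $w$ within $M_i$. Hence $\tau_i$ is continuous.

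It is therefore enough to show that $t_2-t_1$ is locally constant on the analytic set
\[\{(v,w,t_1,t_2)\in\p SM\times\p SM\times\R^2:\ \Phi^1_{t_1}v=w=\Phi^2_{t_2}v\}.\]
By the curve selection lemma \cite{L}, a point in the closure of a semianalytic set is the initial point of an analytic arc otherwise contained in the set. So if $t_2-t_1$ were not locally constant, it would be nonconstant on some analytic arc in our set. Let $x(s)$ and $y(s)$ be the base points of $v$ and $w$ along this arc. The first variation formula gives $t_i'=\langle w,y'\rangle-\langle v,x'\rangle$. The right side does not depend on $i$, a contradiction.
\end{proof}

Suppose that $v_0\in S(\bo)$ and $Q_1(v_0)\neq0$. For $v\in\p SM$ near $v_0$, the function $x^n(\gamma^1_v(t))/t$ has exactly one small zero $t(v)$. It is analytic in $v$, and has the sign of $-v^n/Q_1(v_0)$. When $t(v)>0$ we obtain a short chord of $\bo$. The chord lies inside $M_1$ in the convex case and outside it in the concave case. The comparison of lengths in the next proof is that of \cite{LSU}.

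\begin{lemma}\label{lem chords}
If $\gamma^2_v(t(v))=\gamma^1_v(t(v))\in\bo$ for all $v$ near $v_0$ with $t(v)>0$, then the component under $v_0$ is good.
\end{lemma}

\begin{proof}
Identify the collars by $\phi_0$. Let $x$ and $y$ be the common ends of the two chords, and let $v$ tend to a tangent vector $v'$ near $v_0$. In coordinates, $(y-x)/t(v)$ tends both to $v'$ and to $\Lambda v'$. So the two boundary metrics agree on an open set of vectors, and hence near the base point of $v_0$. Likewise $-2v^n/t(v)$ tends both to $Q_1(v')$ and to $Q_2(v')$, so these are equal. By \eqref{normal eq}, the interiors of both chords lie strictly on one and the same side of $\bo$.

If the component is bad, then $g_2-g_1=(x^n)^kf$, where $k\geq1$ and $f=f_{\alpha\beta}dx^\alpha dx^\beta$ does not vanish on any open subset of the component. Choose $v'$ as above with $f(v',v')\neq0$, and take $v$ close to $v'$. Then $g_2-g_1$ has one strict sign on the velocities of both open chords. If it is positive, the $g_1$-length of the second chord is less than $t(v)$. If it is negative, the $g_2$-length of the first chord is less than $t(v)$. Both are impossible, since short geodesics minimize length.
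\end{proof}

We can now remove the condition on conjugate points from the boundary determination. The idea is that the two ends of a short exterior chord lead to the same exit vector. Such chords can therefore be read off from the analytic continuation of the scattering map.

\begin{proposition}\label{prop collar}
If $v_0\in S(\bo)$ and $\ell_1(v_0)<\infty$, then the component under $v_0$ is good.
\end{proposition}

\begin{proof}
Step 1: A component having a direction $u$ with $Q_1(u)<0$ is good. Indeed, for inward $v$ near $u$ we have $\ell_1(v)=t(v)$, and $(v,\Sigma(v))$ is close to $(u,u)\in\cR$. Lemma \ref{lem c} gives $\ell_2(v)=t(v)$, and Lemma \ref{lem chords} applies.

Step 2: On a bad component, therefore, $Q_1\geq0$. By \eqref{normal eq}, the $g_1$-geodesics near it satisfy $\ddot x^n\geq-C|x^n|$. This has two consequences. First, if such a geodesic is tangent to the component at $t=0$, and $x^n=at^m+O(t^{m+1})$ with $a\neq0$, then $a>0$. So no geodesic leaves $M_1$ tangentially through a bad component. Second, by Sturm comparison, a geodesic entering the interior from a bad component cannot return to $\bo$ before some fixed positive time.

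Step 3: Suppose the proposition fails for $v_0$. Replace $v_0$ by the last contact of its geodesic in $M_1$ that is tangent to a bad component, and let the contacts from there on be $v_0,v_1,\dots,v_m=\Sigma(v_0)$. Then $m\geq1$, the vectors $v_1,\dots,v_{m-1}$ lie over good components, and $v_m$ is either transversal or over a good component. If $v_m$ is transversal, let $H$ be a small piece of $\bo$ about its base point. Otherwise, follow the geodesic a little way into the outer collar, and let $H$ be a small piece of a level set of $x^n$ which it crosses transversally. In either case, $\gamma^1_{v_0}$ and $\gamma^2_{v_0}$ arrive at $H$ with the same transversal vector, under the identification by $\Lambda$ or $d\phi_0$.

The implicit function theorem provides analytic arrival times $T_i(v)$ at $H$ and arrival vectors $P_i(v)=\Phi^i_{T_i(v)}v$. They are defined on a full neighborhood $N$ of $v_0$ in $\p SM$, which includes outward vectors. We claim that, if $N$ is small, all inward $v\in N$ satisfy
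\begin{equation}\label{arrival}
P_2(v)=P_1(v),\qquad T_2(v)=T_1(v)+c(v_0,v_m).
\end{equation}
By Step 2, the contacts of $\gamma^1_v$ during $(0,T_1(v)]$ are all close to vectors among $v_1,\dots,v_m$. Cut the geodesic into its maximal segments in $M_1$ and its exterior segments. Each exterior segment stays close to a single $v_j$, in a good collar, and so is also a geodesic of $g_2$. Each maximal segment in $M_1$ runs from a vector $a$ near some $v_j$ to a vector $\Sigma(a)$ near some $v_k$. Replace it by the geodesic of $M_2$ from $a$ to $\Sigma(a)$. By Lemma \ref{lem c}, this changes its length by $c(v_j,v_k)$. The changes add up to $c(v_0,v_m)$, and the new segments fit together into a geodesic of $\ti M_2$ from $v$ to $P_1(v)$. Its length is close to $T_2(v_0)$, so it equals $T_2(v)$. This proves the claim.

Step 4: The function $Q_1$ does not vanish identically near $v_0$, for then $\gamma^1_{v_0}$ would run along $\bo$. We choose a tangent $u\in N$ with $Q_1(u)>0$, such that the identification of arrival vectors is analytic near $P_1(u)$. The last requirement is a restriction only when $H\subset\bo$ and $n\geq3$, since $\Lambda$ may then fail to be analytic at the normal vectors. It can be met. Where $Q_1>0$, the flow is transversal to $S(\bo)$, so $P_1$ immerses this manifold of dimension $2n-3$, while the normal vectors have dimension $n-1$.

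By analytic continuation, \eqref{arrival} holds for all $v$ near $u$. Let $t(v)>0$ and $v'=\Phi^1_{t(v)}v$. Then $P_1(v)=P_1(v')$ and $T_1(v)-T_1(v')=t(v)$. By \eqref{arrival} the same is true of $P_2$ and $T_2$, which means that $v'=\Phi^2_{t(v)}v$. Lemma \ref{lem chords} shows that the component is good, a contradiction.
\end{proof}

\section{Continuation of the isometry across the interior}

Part (a) of Theorem \ref{thm analytic} follows from Proposition \ref{prop collar} and the next statement. Trapping plays no role in it, because we only follow the shortest geodesic to a place where the continuation might break down.

\begin{proposition}\label{prop extend}
If the lens data agree and one component of $\bo$ is good, then there is an analytic isometry $\phi:M_1\to M_2$ with $\phi|_{\bo}=id$.
\end{proposition}

We use the classical continuation of germs of isometries (see \cite[Ch.~VI, \S6]{KN}). Let $\cI$ be the space of germs of analytic isometries between open subsets of $\ti M_1$ and $\ti M_2$, with the sheaf topology. It is Hausdorff, by analyticity. The source and target maps $p_i:\cI\to\ti M_i$ are local diffeomorphisms, and we give $\cI$ the metric $p_1^*g_1=p_2^*g_2$.

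Fix $\delta>0$ less than the injectivity radius of $\ti M_i$ at all points of $M_i$, $i=1,2$. If a germ $F$ has source $x\in M_1$ and target $y\in M_2$, then $\exp_y\circ\,dF\circ\exp_x^{-1}$ is analytic on the $\delta$-ball about $x$ and agrees with $F$ near $x$. It is therefore an isometry on the whole ball. Hence:
\begin{itemize}
\item[$(*)$] If $p_1(F)\in M_1$ and $p_2(F)\in M_2$, then each $p_i$ maps the $\delta$-ball about $F$ diffeomorphically onto the $\delta$-ball about $p_i(F)$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop extend}]
Let $\Gamma\subset\cI$ be the compact hypersurface formed by the germs of $\phi_0$ at the points of the good components. Let $O$ be the open set of germs with source in the interior of $M_1$ and target in the interior of $M_2$. A neighborhood of $\Gamma$ is a copy of the good collars, and $O$ meets it in their inner halves. Let $W$ be the union of the components of $O$ that contain these inner halves. Its frontier is the disjoint union of $\Gamma$ and a closed set $\Gamma'$. At a point of $\Gamma'$, at least one of the two projections lies on $\bo$. We claim that $\Gamma'$ is empty.

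Suppose not. Then $\Gamma$ is joined to $\Gamma'$ by rectifiable paths in $\overline W$. By $(*)$, such paths of bounded length stay in a compact set, so there is a shortest one, $\gamma:[0,L]\to\overline W$. Its interior lies in $W$, and it is a geodesic normal to $\Gamma$. For small $s$, the open ball of radius $s$ about $\gamma(L-s)$ lies in $W$, since otherwise there would be a shorter path. The projections of this ball lie in the interiors of the $M_i$. So if $p_i\circ\gamma$ is on $\bo$ at time $L$, it arrives there orthogonally and leaves $M_i$. This happens for at least one $i$. As the lens data agree, it happens for both, and at the same point $y\in\bo$.

Let $F$ represent the germ $\gamma(L)$. For $v\in\p SM$ close to the initial vector of $\gamma$, the geodesic of $\cI$ issuing from $\Gamma$ with vector $v$ stays close to $\gamma$, and $\ell_1(v)=\ell_2(v)$ is close to $L$. Therefore $F$ takes the exit point of $\gamma^1_v$ to the exit point of $\gamma^2_v$. These two points coincide. They fill a neighborhood of $y$ in $\bo$, since $\Sigma$ is a local diffeomorphism at a geodesic having only transversal contacts. Thus $F$ fixes $\bo$ near $y$. It also takes outward normal to outward normal, so $F=\phi_0$ near $y$. The component of $y$ is then good and $\gamma(L)\in\Gamma$, a contradiction.

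Hence $\overline W=W\cup\Gamma$ is a manifold with boundary, and $p_i:\overline W\to M_i$ is a local isometry taking interior to interior and boundary to boundary. By $(*)$ and the connectedness of $M_i$, it is a covering. A point of a good component has exactly one preimage, so the covering has one sheet. The map $\phi=p_2\circ(p_1|_{\overline W})^{-1}$ is the required isometry.
\end{proof}

\begin{example}\label{ex band}
This example is of a well-known kind; compare \cite{CK} and \cite{Zh}. On the band $\pi/3\leq\theta\leq2\pi/3$, with $\omega\in\R/2\pi\mathbb Z$, take the Zoll metrics
\[(1+a\cos\theta)^2d\theta^2+\sin^2\theta\,d\omega^2,\qquad 0\leq a<1.\]
By Clairaut's relation, the geodesics tangent to the boundary are trapped and the transversal ones cross the band. The length of a crossing geodesic and its increment of $\omega$ are integrals of $1+a\cos\theta$ against functions that are independent of $a$ and symmetric about $\pi/2$. So the lens data do not depend on $a$. The curvature is $(1+a\cos\theta)^{-3}$, so no two of the metrics are isometric.
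\end{example}

\section{That the scattering map determines the lengths}

Now assume hypothesis (b). By Proposition \ref{prop collar}, every component is good. Both $\ell_1$ and $\ell_2$ are finite and upper semicontinuous on the compact set $S(\bo)$. So there is a number $T_0$ bounding the length of every geodesic segment in $M_1$ or $M_2$ that is somewhere tangent to $\bo$. On the set of $v\in\p SM$ with $\ell_i(v)>T_0$, there are no tangencies. This set is therefore open, and $\ell_i$ is continuous on it with values in $(T_0,\infty]$, and smooth where finite.

We first deal with the geodesics that come close to being trapped.

\begin{lemma}\label{lem long}
There is $T\geq T_0$ such that $\ell_2(v)=\ell_1(v)$ for all $v\in\p SM$ with $\ell_1(v)>T$.
\end{lemma}

\begin{proof}
Otherwise there are vectors $v_j\to v_\infty$ with $\ell_1(v_j)\to\infty$ and with $\ell_1(v_j)$, $\ell_2(v_j)$ finite and unequal. Then $\ell_1(v_\infty)=\ell_2(v_\infty)=\infty$. Take a coordinate ball $N\subset\p SM$ about $v_\infty$ on which $\ell_1,\ell_2\geq T_0+1$. Passing to a subsequence and exchanging the manifolds if necessary, we may assume that all $v_j$ belong to
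\[N'=\{v\in N:\ell_1(v)<\ell_2(v)<\infty\}.\]
We shall show that $d\ell_2$ is bounded on $N'$. This gives a contradiction. Indeed, follow the straight segment from $v_j$ to $v_\infty$ up to the first point where $\ell_2=\infty$. Before that point $\ell_2-\ell_1$ is constant, by Lemma \ref{lem c}, so we remain in $N'$ and $\ell_2$ remains bounded. This is incompatible with its continuity.

Fix $v\in N'$ and put $b=\ell_2(v)-\ell_1(v)>0$. By $(*)$, the geodesic of $\cI$ issuing from $\Gamma$ with vector $v$ exists up to time $\ell_1(v)$. Let $F$ represent its endpoint. For $(v',t)$ near $(v,\ell_1(v))$ we have
\[dF(\Phi^1_tv')=\Phi^2_tv',\qquad d\phi_0(\Phi^1_tv')=\Phi^2_{t+b}v'.\]
The second equation holds because both sides are orbits of $\Phi^2$ and they agree at $t=\ell_1(v')$. Therefore
\[\Phi^2_b=d(\phi_0\circ F^{-1})\]
on an open neighborhood of $\Phi^2_{\ell_1(v)}v$ in $S\ti M_2$. On that neighborhood, $\Phi^2_b$ preserves the Sasaki metric and the vertical distribution. By analyticity it does so on the whole component $\mathcal C$ of its domain that contains the vectors $\Phi^2_tv$, $0\leq t\leq\ell_1(v)$.

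We claim that $b\leq T_0$. Suppose not, and consider the interior points $q=\gamma^2_v(t)$ and $q'=\gamma^2_v(t+b)$, where $0<t<\ell_1(v)$. The set of $w\in S_qM_2\cap\mathcal C$ for which $\gamma^2_w|_{[0,b]}$ lies in $M_2$ and ends at $q'$ is nonempty and closed. These segments are too long to touch $\bo$, and $\Phi^2_b$ preserves the vertical distribution, so the set is also open. Thus every geodesic from $q$ stays in the interior up to time $b$, and has a conjugate point at that time. This is impossible for a shortest geodesic from $q$ to $\bo$.

Now write $\ell_2(v)=kb+s$ with $k$ an integer and $0\leq s<b\leq T_0$. Then $\Phi^2_{\ell_2(v)}=\Phi^2_s\circ(\Phi^2_b)^k$, and along the orbit of $v$ each factor $\Phi^2_b$ acts at a point of $\mathcal C$. So the differential of $\Phi^2_t$ at $v$, for $t=\ell_2(v)$, is bounded independently of $v\in N'$. The exit angle is bounded below, because $-\Sigma(v)$ belongs to the compact set $\{\ell_2\geq T_0+1\}\cap\p SM$, which contains no tangent vector. Differentiating the equation $x^n(\gamma^2_v(\ell_2(v)))=0$, we obtain the bound on $d\ell_2$.
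\end{proof}

The remaining argument is topological. For generic non-trapping surfaces without conjugate points, the conclusion was obtained in another way by Croke and Wen \cite{CW}.

\begin{proposition}\label{prop lengths}
Under hypothesis (b), $\ell_1=\ell_2$ on $\p SM$.
\end{proposition}

\begin{proof}
We construct a covering space $\cA\to SM_1$ on whose fibers the discrete group $\R$ acts simply transitively. If the maximal geodesic of $M_1$ through $z\in SM_1$ has finite length, let $C(z)$ be its finite set of contacts, and put
\[\cA_z=\{a:C(z)\to\R\ :\ a(w)-a(v)=c(v,w)\text{ for all }v,w\in C(z)\}.\]
These are the restrictions of $\ell_1-\ell_2$ to $C(z)$, plus constants. If the length is infinite, put $\cA_z=\R$, regarded as a set of constant functions.

The vectors whose maximal geodesic is longer than $T$ form an open set. Over it all fibers consist of constants, by Lemma \ref{lem long}, and this gives a trivialization there. Now let $z$ have a geodesic of finite length. By semicontinuity the same holds for all $z'$ near $z$, and each element of $C(z')$ is close to exactly one element of $C(z)$. By Lemma \ref{lem c}, composition with this map $C(z')\to C(z)$ is a bijection $\cA_z\to\cA_{z'}$. This gives a trivialization near $z$. On overlaps, any two of our trivializations differ by a locally constant translation, so they define a covering.

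Over $\p SM$ there is a continuous section $\sigma_0$, which picks the element $a\in\cA_v$ with $a(v)=0$. There is also an involution of $\cA$ over $z\mapsto-z$, which takes $a$ to the function $v\mapsto-a(-v)$. It is well defined because $c(-v,-w)=-c(v,w)$. It is continuous, preserves $\sigma_0$, and reverses the sign of translations.

For $x\in M_1$, parallel transport along a path to the boundary deforms the sphere $S_xM_1$ into $\p SM$. So $\cA$ has a continuous section over this sphere, and hence over $SU$ for any contractible neighborhood $U$ of $x$. Both sets are connected, so over each of them the continuous sections differ by constants. The involution acts on these sections as a reflection of the line, and fixes exactly one. By uniqueness, the fixed sections fit together into a continuous section $\sigma$ over $SM_1$ which equals $\sigma_0$ over $\p SM$.

As $z$ moves along a maximal geodesic of finite length, $C(z)$ does not change, and by continuity neither does the function $a=\sigma(z)$. When $z$ passes through a contact $v$, we find $a(v)=0$. Hence $a=0$, and $\ell_1-\ell_2$ is constant on $C(z)$. It vanishes at the exit vector, so it vanishes on $C(z)$. On geodesics of infinite length, the only possible contact is a transversal end, where $\ell_1$ and $\ell_2$ are both $0$ or both $\infty$.
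\end{proof}

Propositions \ref{prop extend} and \ref{prop lengths} complete the proof of Theorem \ref{thm analytic}.

\begin{example}\label{ex cap}
We adapt an example from \cite{CW}. With $\theta$ the colatitude and $\omega$ the longitude on the round sphere, let
\[D=\{\theta<\tfrac\pi2-\tfrac14(1-\cos3\omega)\}.\]
Its closure touches the equator at three equally spaced points, and embeds in $\R P^2$. The disc $S^2\setminus D$ and the M\"obius band $\R P^2\setminus D$ are analytic and have a common boundary. Every great circle other than the equator separates two of the three points, and so passes through $D$. Its image in $\R P^2$ meets $\overline D$ in the same points and in the same cyclic order. The two surfaces therefore have the same scattering data, although in each of them only the equator is trapped.
\end{example}

\section{Solving a transport equation on a nearly round sphere}

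We turn to Theorem \ref{thm smooth}. Let $Z$ be the unit circle bundle of $(S^2,g_{\mathrm{rd}})$, and $\alpha$ its Liouville form. Let $R_\theta$ be the rotation of the fibers and $V$ its generator. A function on $Z$ is called even or odd according to its parity under $R_\pi$. For $f\in C^\infty(S^2)$, rescaling identifies $Z$ with the unit circle bundle of $e^{2f}g_{\mathrm{rd}}$. The Liouville form of that metric becomes $\alpha_f=e^f\alpha$, and its geodesic vector field $X_f$ is the Reeb field of $\alpha_f$. We write $\Phi^f_t$ for the flow of $X_f$.

Fix the cap $B=\{x_3\geq\frac13\}$. Let $\cE$, $\cO$ and $\cH$ be the spaces of real smooth functions vanishing over $B$ which are, respectively, even on $Z$, odd on $Z$, and defined on $S^2$. The linearization of our problem will be the operator
\[L_f:\cO\times\cH\to\cE,\qquad L_f(u,h)=X_fu+h.\]

We use the language of \cite{H}, with $\|\cdot\|_s$ denoting the $C^s$ norm. A continuous map $P$ is tame if locally $\|P(a)\|_s\leq C_s(1+\|a\|_{s+r})$ for a fixed $r$ and all $s$. It is smooth tame if it and all its derivatives are tame. The smooth sections of a vector bundle over $Z$ or $S^2$ that vanish over $B$ form a tame space, and so do the even and odd ones among them. Nonlinear differential operators, composition of maps, inversion of diffeomorphisms, and integration over a parameter are smooth tame, as are composites of smooth tame maps \cite[Part II]{H}. So is the passage from a vector field on $Z$ to its flow on a bounded time interval, by Gronwall's inequality and interpolation. We need the following two results, which are Theorems II.3.1.1 and III.1.1.3 of \cite{H}.

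\begin{theorem}[Hamilton]\label{thm NM}
(i) If a smooth tame family of linear maps is invertible and the family of inverses is tame, then the latter is smooth tame.

(ii) Let $P$ be a smooth tame map from a neighborhood of $0$ in a tame space to a tame space, with $P(0)=0$. If $DP$ has a smooth tame family of right inverses on this neighborhood, then $P$ has a smooth right inverse, defined near $0$ and taking $0$ to $0$.
\end{theorem}

We begin at the round metric.

\begin{lemma}\label{lem round}
$L_0$ has a continuous linear right inverse $J$, and its kernel contains a pair $(u_*,h_*)$ with $h_*\neq0$.
\end{lemma}

\begin{proof}
Suppose first that $w\in\cE$ has integral zero over every orbit of $X_0$. Then $u_0=\frac1{2\pi}\int_0^{2\pi}t\,w\circ\Phi^0_t\,dt$ solves $X_0u_0=w$. A great circle meeting $B$ does so in a single arc, which contains its highest point, and $u_0$ is constant along that arc. On each oriented great circle, subtract the value of $u_0$ at the highest point, multiplied by a cutoff function of that point which is $1$ on $B$ and $0$ near the equator. The result is a smooth solution vanishing over $B$. Its odd part $u\in\cO$ also solves $X_0u=w$.

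Now let $w\in\cE$ be arbitrary. The Funk transform, which integrates over great circles, is a topological automorphism of the smooth antipodally symmetric functions on $S^2$ (see \cite{Gu}). So there is one such function $h_0$ with the same integrals as $w$. Choose a smooth $\beta$ vanishing on $B$ with $\beta(x)+\beta(-x)=2$. Then $h=\beta h_0\in\cH$ has the same integrals again, and the first paragraph applies to $w-h$. This defines $J$. Finally, take any nonzero $h_*\in\cH$ with $h_*(-x)=-h_*(x)$, and apply the first paragraph to $-h_*$.
\end{proof}

The difference $X_f-X_0$ costs a derivative, so we cannot simply perturb $J$. We first solve the equation up to a smoothing error. Let
\[\Pi_la(z)=\frac1{2\pi}\int_0^{2\pi}a(R_\theta z)e^{-il\theta}d\theta,\qquad \Pi^e=\sum_{l=2,4,\dots}\Pi_l,\qquad\Pi^o=\sum_{l=1,3,\dots}\Pi_l.\]
These operators are tame and act on each fiber separately. In coordinates where the metric is $e^{2\mu}(dy_1^2+dy_2^2)$,
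\[X_f=e^{-\mu}\big(\cos\theta\,\p_1+\sin\theta\,\p_2+(\p_2\mu\cos\theta-\p_1\mu\sin\theta)\,\p_\theta\big).\]
So $X_f$ changes the Fourier degree $l$ by $\pm1$, and for every $u$,
\begin{equation}\label{commute}
\Pi^eX_fu=X_f\Pi^ou-\Pi_0X_f\Pi^ou.
\end{equation}
This is a form of the commutator formula of \cite{PU}. The last term is a function on $S^2$. Hence, modulo the range of $L_f$, we may move a function along the flow before applying $\Pi^e$ to it. We shall move each high frequency piece to a place where its vertical frequency is negative, and there $\Pi^e$ almost annihilates it. This is possible because the vertical frequency behaves like a Jacobi field, and so changes sign.

\begin{lemma}\label{lem parametrix}
For $f$ near $0$ in $C^\infty(S^2)$, there is a smooth tame family of linear maps $A_f:\cE\to\cO\times\cH$ such that $E_f=I-L_fA_f$ satisfies
\begin{equation}\label{smoothing}
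\|E_fw\|_s\leq C_s(1+\|f\|_{s+r})\,\|w\|_1
\end{equation}
for a fixed $r$ and all $s$. Moreover, $E_f\to E_0$ in the operator norm of $C^1$ as $f\to0$.
\end{lemma}

\begin{proof}
Step 1: We move $w$ away from the cap. Let $B_1=\{x_3\geq\frac14\}$ and $B_2=\{x_3\geq\frac15\}$. Let $\chi$ be a smooth function equal to $1$ on $B_1$ and supported in the interior of $B_2$. The odd function $q(x,v)=v_3$ satisfies $X_fx_3=e^{-f}q$ and $X_0q=-x_3$. So $X_fq<0$ over $B_2$ for small $f$. From any $z$ over $B_2$, follow the orbit in the direction in which $x_3$ increases. It stays over $B_2$ and reaches $q=0$ at a signed time $t_f(z)$. Put
\[u_1=-\chi\int_0^{t_f}w\circ\Phi^f_t\,dt,\qquad w_1=w-X_fu_1=(1-\chi)w+(X_f\chi)\int_0^{t_f}w\circ\Phi^f_t\,dt.\]
The function $u_1$ is odd. It vanishes over $B$, because an orbit rising from $B$ stays in $B$. The function $w_1$ is even and vanishes over $B_1$. Taking $q$ as the variable of integration expresses $u_1$ through the flow of $X_f/X_fq$, cut off outside $B_2$. Thus $u_1$ is a smooth tame function of $(f,w)$. Writing $w_1=w_1^f$, we also have
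\begin{equation}\label{w1}
\|w^f_1\|_0\leq C\|w\|_0,\qquad\|w^f_1-w^0_1\|_0\leq o(1)\|w\|_1\quad\text{as }f\to0.
\end{equation}

Step 2: We choose the times. Let $z\in Z$ lie over $S^2\setminus B$, and let $\zeta\neq0$ be a covector at $z$. We claim that there is a time $t$ such that the round orbit from $z$ to $\Phi^0_{-t}z$ avoids $B$, and
\[\zeta(X_0)\neq0\quad\text{or}\quad\zeta((\Phi^0_t)_*V)<0.\]
Indeed, $B$ is smaller than a hemisphere, so the times satisfying the first requirement fill an interval longer than $\pi$. The Jacobi equation gives $(\Phi^0_t)_*V=\cos t\,V+\sin t\,X^\perp$, where $X_0,V,X^\perp$ is a frame on $Z$. If $\zeta(X_0)=0$, then $\zeta((\Phi^0_t)_*V)$ is a nonzero combination of $\cos t$ and $\sin t$, which is negative somewhere on that interval.

These conditions are open in $z$, $\zeta$, $t$ and the metric. By compactness, we can cover the closure of the part of $Z$ over $S^2\setminus B_1$ by finitely many charts $\kappa_j:N_j\to(0,2\pi)^3$, and find $c_0>0$ and a finite set of functions $\rho\in C_c^\infty(\R)$ of integral $1$, with the following property. To each $j$ and $k\in\mathbb Z^3$ one of these functions $\rho_{jk}$ is assigned, and for small $f$ and $t\in\operatorname{supp}\rho_{jk}$:
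\begin{itemize}
\item the orbits of $X_f$ from $N_j$ to $\Phi^f_{-t}(N_j)$ avoid $B$;
\item on $N_j$, the covector $\zeta=d(k\cdot\kappa_j)$ satisfies
\begin{equation}\label{alternative}
|\zeta(X_f)|\geq c_0|k|\quad\text{or}\quad\zeta((\Phi^f_t)_*V)\leq-c_0|k|.
\end{equation}
\end{itemize}
We may take each $\kappa_j$ to be the restriction of a smooth map $Z\to\R^3$.

Step 3: We define $A_f$. Choose real $\chi_j\in C_c^\infty(N_j)$ with $\sum\chi_j^2=1$ over $S^2\setminus B_1$. Expanding $\chi_jw_1$ in a Fourier series in the chart $\kappa_j$, we obtain
\[w_1=\sum_{j,k}b_{jk}a_{jk},\qquad a_{jk}=\chi_je^{ik\cdot\kappa_j},\qquad|b_{jk}|\leq C\|w_1\|_0.\]
Put
\begin{align*}
w_2&=\sum_{j,k}b_{jk}\int\rho_{jk}(t)\,a_{jk}\circ\Phi^f_t\,dt,\\
u_2&=-\sum_{j,k}b_{jk}\int\rho_{jk}(t)\int_0^ta_{jk}\circ\Phi^f_{t'}\,dt'\,dt.
\end{align*}
Then $w_1=X_fu_2+w_2$, and both $u_2$ and $w_2$ vanish over $B$. They are smooth tame functions of $(f,w)$. To see this, collect the terms with the same $j$ and the same $\rho$. There are finitely many groups, and summing a Fourier series over a fixed subset of $\mathbb Z^3$ is a tame linear operation.

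Since $w_1$ is real and even, $w_1=\Pi_0w_1+2\Re\Pi^ew_1$. By \eqref{commute},
\[w=X_f\big(u_1+2\Re\Pi^ou_2\big)+\Pi_0\big(w_1-2\Re X_f\Pi^ou_2\big)+2\Re\Pi^ew_2.\]
The first two terms have the form $X_fu+h$ with $(u,h)\in\cO\times\cH$. We let $A_fw$ be this pair, so that $E_fw=2\Re\Pi^ew_2$.

Step 4: We estimate the error. We have $\Pi^ew_2=\sum b_{jk}e_{jkl}$, summed over $j$, $k$ and $l=2,4,\dots$, where
\[e_{jkl}(z)=\frac1{2\pi}\int_0^{2\pi}\!\!\int\rho_{jk}(t)\,\chi_j(G)\,e^{i(k\cdot\kappa_j(G)-l\theta)}\,dt\,d\theta,\qquad G=\Phi^f_t(R_\theta z).\]
Put $\lambda=|k|+l$, and write the phase as $\lambda\psi$. Its derivatives in $t$ and $\theta$ are $\zeta(X_f)$ and $\zeta((\Phi^f_t)_*V)-l$, evaluated at $G$. Since $l>0$, either alternative in \eqref{alternative} gives
\[|\nabla\psi|\geq c_1>0,\qquad\nabla=(\p_t,\p_\theta),\]
on the support of the integrand, with $c_1$ independent of $k$, $l$ and $f$. Let $\Theta$ denote the collection formed by the amplitude and the first derivatives of $\psi$ in $(z,t,\theta)$. Uniformly in $k$ and $l$, it is bounded and satisfies $\|\Theta\|_m\leq C_m(1+\|f\|_{m+r_0})$ for a fixed $r_0$.

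Differentiate $e_{jkl}$ at most $s$ times in $z$. Each resulting term contains a factor $\lambda^p$ and a product of derivatives of $\Theta$ of total order at most $s-p$. In this term, integrate by parts $p+5$ times, using the operator $(i\lambda)^{-1}|\nabla\psi|^{-2}\nabla\psi\cdot\nabla$. We are left with $\lambda^{-5}$ times bounded factors times products of derivatives of $\Theta$ of total order at most $s+5$. By the interpolation inequalities, such a product is at most $C_s(1+\|\Theta\|_{s+5})$. Hence, with $r=r_0+5$,
\[\|e_{jkl}\|_s\leq C_s(1+\|f\|_{s+r})\,(|k|+l)^{-5}.\]
This is summable over $k\in\mathbb Z^3$ and $l$, and \eqref{smoothing} follows from \eqref{w1}. Each $e_{jkl}$ depends continuously on $f$. So the last assertion of the lemma follows from \eqref{w1} and dominated convergence.
\end{proof}

\begin{proposition}\label{prop inverse}
For $f$ in a neighborhood $\mathcal U$ of $0$ in $C^\infty(S^2)$, the maps
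\[\cO\times\cH\to\cE\times\R,\qquad(u,h)\mapsto\Big(X_fu+h,\ \int_{S^2}hh_*\Big),\]
have a smooth tame family of right inverses.
\end{proposition}

\begin{proof}
By \eqref{smoothing} and the continuity of $J$, we have $\|JE_0w\|_s\leq C_s\|w\|_1$. In particular $JE_0$ is tame. Now
\[L_f(A_f+JE_0)=I-K_f,\qquad K_f=E_f-E_0-(L_f-L_0)JE_0.\]
The smooth tame family $K_f$ satisfies \eqref{smoothing}, and $\|K_fw\|_1\leq\frac12\|w\|_1$ for $f$ near $0$. Therefore
\[\|K_f^mw\|_s\leq C_s(1+\|f\|_{s+r})\,2^{1-m}\|w\|_1,\qquad m\geq1.\]
So the series $\sum_{m\geq0}K_f^m$ converges in $\cE$ and defines a tame family of inverses of $I-K_f$. By Theorem \ref{thm NM}(i), $J_f=(A_f+JE_0)(I-K_f)^{-1}$ is a smooth tame family of right inverses of $L_f$.

The pair $(I-J_fL_f)(u_*,h_*)$ lies in the kernel of $L_f$ and equals $(u_*,h_*)$ for $f=0$. For small $f$, its second component thus has nonzero integral against $h_*$. Adding the appropriate multiple of this pair to $J_fw$, we can prescribe $\int hh_*$ as well.
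\end{proof}

\section{That the conjecture fails for smooth metrics}

We first deform the metric on the whole sphere.

\begin{proposition}\label{prop conjugacy}
Let $f\in\mathcal U$. For small $|s|$ there are functions $h_s\in\cH$ and diffeomorphisms $\Psi_s$ of $Z$, smooth in $s$ and with $h_0=0$, such that $\Psi_s$ is the identity over $B$ and
\[\Psi_s^*\alpha_{f+h_s}=\alpha_f,\qquad\int_{S^2}h_sh_*=s.\]
\end{proposition}

\begin{proof}
Let $\mathcal Y$ be the space of $R_\pi$-invariant vector fields on $Z$ which vanish over $B$. Let $\mathcal W$ be the space of $1$-forms $\eta$ on $Z$ which vanish over $B$ and satisfy $R_\pi^*\eta=-\eta$. For small $Y\in\mathcal Y$, put $\Psi_Y(z)=\exp_zY(z)$, using the Sasaki metric. This is a diffeomorphism which commutes with $R_\pi$ and is the identity over $B$. Near the origin of $\mathcal Y\times\cH$, define the smooth tame map
\[P(Y,h)=\Big(\Psi_Y^*\alpha_{f+h}-\alpha_f,\ \int hh_*\Big)\in\mathcal W\times\R.\]
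A variation $\dot Y$ of $Y$ gives the vector field $\Xi=\dot\Psi_Y\circ\Psi_Y^{-1}$. The map $\dot Y\mapsto\Xi$ is an automorphism of $\mathcal Y$, and $\Psi_Y^*$ is an automorphism of $\mathcal W$. Both families have smooth tame inverses. With $f'=f+h$, we find
\[DP(Y,h)(\dot Y,\dot h)=\Big(\Psi_Y^*(\mathcal L_\Xi\alpha_{f'}+\dot h\,\alpha_{f'}),\ \int\dot hh_*\Big).\]
So, given $(\eta,s)\in\mathcal W\times\R$, we must solve
\begin{equation}\label{linearized}
\mathcal L_\Xi\alpha_{f'}+\dot h\,\alpha_{f'}=\eta,\qquad\int\dot hh_*=s.
\end{equation}
The function $\eta(X_{f'})$ belongs to $\cE$. Proposition \ref{prop inverse} gives $(u,\dot h)\in\cO\times\cH$ with $X_{f'}u+\dot h=\eta(X_{f'})$ and $\int\dot hh_*=s$. The form $\eta-du-\dot h\,\alpha_{f'}$ then belongs to $\mathcal W$ and annihilates the Reeb field. So it equals $i_{\Xi'}d\alpha_{f'}$ for a unique vector field $\Xi'$ in the contact distribution, and $\Xi'\in\mathcal Y$. By Cartan's formula, $\Xi=uX_{f'}+\Xi'\in\mathcal Y$ solves \eqref{linearized}.

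All these operations are smooth tame, so Theorem \ref{thm NM}(ii) applies. We evaluate the resulting right inverse of $P$ at $(0,s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm smooth}]
Let $f=\epsilon x_2x_3$, which belongs to $\mathcal U$ for small $\epsilon$. We first check that $(M,g)$ is non-trapping. The field $\Omega=x_2\p_{x_3}-x_3\p_{x_2}$ is a Killing field of the round metric. So along a unit speed geodesic of $g$,
\begin{equation}\label{drift}
\frac d{dt}\,g(\Omega,\dot\gamma)=\tfrac12(\mathcal L_\Omega g)(\dot\gamma,\dot\gamma)=\Omega f=\epsilon\,(x_2^2-x_3^2).
\end{equation}
A great circle with unit normal $p$ lies in $M$ only if $p_3^2\geq\frac34$. The integral of $x_2^2-x_3^2$ over it is then $\pi(p_3^2-p_2^2)\geq\frac\pi2$. As $\epsilon\to0$, any sequence of geodesic segments of length $2\pi$ in $(M,g)$ has a subsequence converging to such a great circle. Hence, for small $\epsilon$, equation \eqref{drift} shows that $g(\Omega,\dot\gamma)$ increases by at least $\epsilon$ along every segment of length $2\pi$ in $M$. This quantity is bounded, so no geodesic is trapped.

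Now take $h_s$ and $\Psi_s$ from Proposition \ref{prop conjugacy}. Since $\Psi_s$ matches the contact forms, it matches their Reeb fields:
\[\Psi_s\circ\Phi^f_t=\Phi^{f+h_s}_t\circ\Psi_s.\]
The cap $B$ contains $S^2\setminus M$ together with a neighborhood of $\bo$, and over it $h_s=0$ and $\Psi_s$ is the identity. Thus $\Psi_s$ preserves the part of $Z$ over $M$, fixes every vector at the boundary, and takes orbits to orbits of the same duration. It follows that $e^{2h_s}g$ is non-trapping and has the same lens data as $g$.

Finally, an isometry from $e^{2h_s}g$ to $e^{2h_{s'}}g$ which fixes the points of $\bo$ is a conformal map of a closed disc equal to the identity on its boundary. It is therefore the identity. Then $h_s=h_{s'}$, and integration against $h_*$ gives $s=s'$.
\end{proof}

\end{document}
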